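# A valuative criterion for the existence of Bismut Hermitian–Einstein 3-folds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A quasi-regular non-Kähler Bismut Hermitian–Einstein 3-fold is a torus bundle over a Kähler orbifold surface that solves a sixth order PDE. We attach to the cohomological data of this PDE an algebraic invariant $\delta$, computed from volumes of divisors over the surface, and prove a Yau–Tian–Donaldson theorem. A solution exists if $\delta>1$, and the converse holds when the surface has no holomorphic vector fields. As applications, a rational elliptic surface carries a solution precisely when its Weierstrass model is GIT polystable, and every del Pezzo surface of degree 1 or 2 carries an anticanonical solution for every admissible torus bundle.

## 1. Introduction

### 1.1. Motivation

A Hermitian metric is *Bismut Hermitian–Einstein* (BHE) if it is pluriclosed and its Bismut–Ricci form vanishes. By [ABLS], a compact non-Kähler BHE 3-fold $N$ has two distinguished commuting Killing fields. It is *quasi-regular* if they generate a torus, and *regular* if this torus acts freely. The quotient $M$ is then an orbifold surface with a Kähler metric $g$ such that

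$$\mathcal Z^\beta(g):=\Delta_gR+\tfrac12R^2-\|\mathrm{Rc}\|^2-\|\theta\|^2=0,\qquad R>0.\tag{1.1}$$

Here $\Delta_g$ is the non-negative Laplacian and $\theta$ is the harmonic representative of a $(1,1)$-class $2\pi\beta$. Write $2\pi\alpha$ for the Kähler class and $c_1$ for the orbifold first Chern class. Then

$$\alpha\cdot\beta=0,\qquad c_1^2+\beta^2=0,\qquad \bar c:=c_1\cdot\alpha>0.\tag{1.2}$$

Conversely, a solution of (1.1) gives a BHE structure on any smooth principal $T^2$-orbibundle whose Euler classes have the same real span as $c_1$ and $\beta$. For $\beta=0$, (1.1) is the Box equation of supergravity [CGMS].

The known solutions come from explicit constructions [CGMS, ALL, PR] or from the gluing theorem of Apostolov, Lahdili, Lee and Rochon [ALLR], which works near the boundary of the Kähler cone. Obstructions of Futaki and Matsushima type were found in [ALL], and topological ones in [St]. The moment map pictures of [ALL] and [De] suggest the following question.

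**Question 1.** Is the solvability of (1.1) equivalent to an algebro-geometric condition on $(M,\alpha,\beta)$?

As explained in [ALL], even the necessity of a stability condition was open. The Mabuchi functional of (1.1) is only known to be convex along smooth geodesics of positive scalar curvature.

### 1.2. The existence theorem

Throughout, $M$ is a compact Kähler orbifold surface with $b_1(M)=0$, which is automatic when $N$ is simply connected. The class $\alpha$ is Kähler and (1.2) holds. Since $\bar c>0$, we have $H^{2,0}(M)=0$, so $M$ is projective and every real $(1,1)$-class is the class of an $\mathbb R$-divisor.

Let $v=\operatorname{ord}_Y$, where $Y$ is a prime divisor on a birational model of $M$, and let $A(v)$ be its orbifold log discrepancy. For an ample class $L$, put

$$\Phi_v(L)=\int_0^\infty\operatorname{vol}(L-\lambda Y)\,d\lambda,\qquad Q_v(L)=\tfrac12\big(\partial_{c_1}^2+\partial_\beta^2\big)\Phi_v(L).$$

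We show below that these derivatives exist and that $Q_v\ge0$. Define

$$\delta(M,\alpha,\beta)=\inf_v\frac{2\bar c\,A(v)}{Q_v(\alpha)}.$$

**Theorem 1.** Let $(M,\alpha,\beta)$ be as above.

(a) If $\delta>1$, then (1.1) has a solution in $2\pi\alpha$.

(b) If (1.1) has a solution in $2\pi\alpha$, then $\delta\ge1$. If moreover $M$ has no non-zero holomorphic vector field, then $\delta>1$.

So, in the absence of holomorphic vector fields, **a solution exists if and only if $\delta>1$**. Part (a) does not assume that $\alpha$ contains a metric of positive scalar curvature.

For example, let $Y$ be a fibre of $\mathbb P^1\times\mathbb P^1$ and $\alpha=(a,b)$. Then $\Phi_v=a^2b$ and $Q_v=4(a+b)=2\bar c$. The Bismut-flat structures on $S^3\times S^3$ therefore have $\delta=1$.

Theorem 1 is modelled on the valuative criterion for Kähler–Einstein metrics on Fano varieties [Fu, Li1, FO, BBJ]. The known criteria for constant scalar curvature [BJ2, DZ, Tr] range over arbitrary degenerations. For (1.1) a single divisor suffices, although $M$ need not be Fano and $\alpha$ is arbitrary.

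### 1.3. Applications

The first application settles the existence problem on an eight-dimensional family of surfaces.

**Theorem 2.** Let $M$ be a relatively minimal rational elliptic surface with a section, so that $\beta=0$. Then (1.1) has a solution in some Kähler class if and only if either all fibres are reduced, or $M$ has two fibres of type $I_0^*$. If all fibres are reduced and $\alpha$ is any Kähler class, there is a solution in $2\pi(\alpha+nc_1)$ for all large $n$.

By Miranda [Mi], this is exactly GIT polystability of the Weierstrass model. Each solution gives a regular BHE structure on $S^1\times9(S^2\times S^3)$. The case of two $I_0^*$ fibres is due to [ALLR]. Hattori [Ha] found the same threshold for adiabatic K-stability of these surfaces.

The second application is an analogue of Tian's criterion [Ti]. Let $\operatorname{lct}(M)$ denote the global log canonical threshold of $c_1$.

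**Theorem 3.** Suppose that $\alpha=c_1$ is ample and that $c_1\pm\beta/\sqrt3$ are nef. Then $\delta\ge\frac32\operatorname{lct}(M)$. In particular, on every smooth del Pezzo surface of degree 1 or 2, and for every $\beta$ satisfying (1.2), equation (1.1) has a solution in $2\pi c_1$.

When $\beta$ is proportional to a rational class, the simply connected total spaces are $(k-1)(S^2\times S^4)\sharp k(S^3\times S^3)$ with $k=8$ and $k=7$ respectively [St].

### 1.4. General approach

We let the Kähler class move in the plane $\alpha_z=\alpha+z_1c_1+z_2\beta$. The Mabuchi functional of (1.1) is then minus the $z$-Laplacian of the Monge–Ampère energy, and this energy is affine along weak geodesics. This replaces the missing convexity. The proof has three further ingredients.

- A maximum principle for second derivatives of volumes reduces any finite set of valuations to a single one. It plays the role of the minimal model program in [LX].
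- A volume inequality propagates along weak geodesics, in the spirit of [BB]. We prove it with the Aubin–Yau regularization of [Be], also used in [DZ]. Combined with rays and multiplier ideals as in [BBJ], it turns $\delta>1$ into a Moser–Trudinger inequality.
- The a priori estimates use a rank four version of the Hermite–Einstein structure found in [GJS], together with auxiliary Monge–Ampère equations as in [CC, GPS].

### 1.5. Outlook

Theorem 1 does not decide existence when $\delta=1$ and $M$ has holomorphic vector fields. We expect a version of $\delta$ relative to a maximal torus to do so. We do not treat uniqueness or irregular BHE structures. In higher dimension the argument of Section 3 breaks down, as it relies on the Hodge index theorem for surfaces.

### 1.6. Outline and conventions

Section 2 derives Theorems 2 and 3 from Theorem 1. Section 3 is algebraic. Section 4 proves Theorem 1(b) and the Moser–Trudinger inequality, and Section 5 proves Theorem 1(a).

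From now on $dd^c=\frac i{2\pi}\partial\bar\partial$, $\omega\in\alpha$, $\theta\in\beta$, $V=\alpha^2$, and $\rho(\omega)\in c_1$ is the Ricci form. We write $\Delta=\operatorname{tr}_\omega dd^c$ and define $r$ by $\rho\wedge\omega=r\,\omega^2$. By [ALL], (1.1) is equivalent to

$$Z(\omega):=\rho^2+\theta^2-4\,dd^cr\wedge\omega=0,\qquad r>0.$$

For a function $f$ near $0\in\mathbb R^2$, put

$$\overline Df=\limsup_{\epsilon\to0}\frac1{2\epsilon^2}\sum_{i=1,2}\big(f(\epsilon e_i)+f(-\epsilon e_i)-2f(0)\big).$$

If $f$ is smooth, this is half its Laplacian.

Let $T_v(L)$ be the pseudoeffective threshold of $v$. We use two standard bounds. First, $T_v\le CA(v)$, locally uniformly in $L$. Second, $\Phi_v(L)\le\frac23L^2\,T_v(L)$, because $-\frac d{d\lambda}\operatorname{vol}(L-\lambda Y)$ is concave on $(0,T_v)$.

The pluripotential theory we quote is usually stated for manifolds. On an orbifold, local statements and maximum principle arguments are applied in uniformizing charts. Global statements are applied on a resolution, where Kähler classes become big and nef.

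## 2. Examples of regular BHE 3-folds: deriving Theorems 2 and 3 from Theorem 1

### 2.1. Properties of $Q_v$

The following is proved in §3.3.

**Proposition 2.1.1.** (i) For every class $\gamma$, the derivative $H_v(L,\gamma)=\frac12\partial_\gamma^2\Phi_v(L)$ exists and is a convex function of the ample class $L$. Hence, if $L\pm\epsilon\gamma$ are nef,

$$2\epsilon^2H_v(L,\gamma)\le\Phi_v(L+\epsilon\gamma)+\Phi_v(L-\epsilon\gamma)-2\Phi_v(L).\tag{2.1}$$

(ii) Locally uniformly in $L$, we have $0\le Q_v\le CT_v$, and $Q_v$ is $CT_v$-Lipschitz.

(iii) If $\beta=0$, $c_1$ is nef and $D$ is an effective anticanonical divisor, then $Q_v(\alpha)\ge\bar c\,v(D)$.

In particular, for fixed $\beta$, the classes with $\delta>1$ form an open convex cone in $\beta^\perp$.

### 2.2. Proof of Theorem 2

Here $c_1$ is the class of a fibre. Let $\ell$ be the least log canonical threshold of a fibre. By Kodaira's classification, $\ell\ge2/3$ if all fibres are reduced. Otherwise $\ell\le1/2$, with equality only if every non-reduced fibre has type $I_n^*$. Proposition 2.1.1(iii) gives $\delta\le2\ell$ in every Kähler class.

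Suppose there is a non-reduced fibre and a solution. By Theorem 1(b), $\ell=1/2$ and $M$ has a non-zero holomorphic vector field. Its flow preserves the fibration and the section, so it acts non-trivially on the base. Thus there are at most two singular fibres and the $j$-invariant is constant. Counting Euler numbers leaves two fibres of type $I_0^*$.

Such a surface is the minimal resolution of $(C\times\mathbb P^1)/\pm1$ for an elliptic curve $C$. It carries solutions by [ALLR, Example 2.3.3], whose argument does not depend on the lattice of $C$.

Now suppose that all fibres are reduced. Put $q(n)=Q_v(\alpha+nc_1)$, and let $P_\lambda$ be the positive part of $\alpha+nc_1-\lambda Y$. Since $c_1$ is nef and $c_1^2=0$, we have $0\le P_\lambda\cdot c_1\le\bar c$. Therefore

$$\int_0^nq\le\tfrac12\partial_{c_1}\Phi_v(\alpha+nc_1)=\int P_\lambda\cdot c_1\,d\lambda\le\bar c\,T_v(\alpha+nc_1)=O(n).$$

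As $q$ is convex and non-negative, it must be non-increasing. Hence $q(n)\le\bar c\,T_v(c_1+\alpha/n)$.

Every closed positive current in $c_1$ is an average of fibres, so its singularity exponent is at least $\ell$. By the semicontinuity theorem of [DK],

$$\liminf_{n\to\infty}\ \inf_v\frac{A(v)}{T_v(c_1+\alpha/n)}\ge\ell.$$

So $\delta(M,\alpha+nc_1,0)\to2\ell>1$, and Theorem 1(a) applies. ∎

**Remark 2.2.1.** The same obstruction shows that the case $k=4$, $\mathcal Z=0$ of [ALLR, Theorem 6] needs a stability hypothesis on the four points. If they lie on a curve of bidegree $(1,1)$, the parabolic structure is not stable. The blown-up surface then has a nef anticanonical divisor of type $I_0^*$ and no vector fields, so (1.1) has no solution.

### 2.3. Proof of Theorem 3

Put $L_\pm=c_1\pm\beta/\sqrt3$, so that $L_\pm^2=\frac23V$. By homogeneity, $H_v(c_1,c_1)=3\Phi_v(c_1)$. Using (2.1) and the concavity of $T_v$,

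$$Q_v(c_1)\le\tfrac32\big(\Phi_v(L_+)+\Phi_v(L_-)\big)\le\tfrac23V\big(T_v(L_+)+T_v(L_-)\big)\le\tfrac43V\,T_v(c_1).$$

Since $\bar c=V$ and $\operatorname{lct}(M)=\inf A/T_v$, the first claim follows.

On a del Pezzo surface of degree $V$, the Hodge index theorem gives $|\beta\cdot C|\le\sqrt{V+1}$ for every $(-1)$-curve $C$. So $L_\pm$ are nef when $V\le2$. In these degrees $\operatorname{lct}(M)\ge3/4$ by [Ch], and hence $\delta\ge9/8$. ∎

## 3. A maximum principle for second derivatives of volumes

### 3.1. Algebraic preliminaries

We now allow valuations $v=c\operatorname{ord}_Y$ with $c\in\mathbb Q_{\ge0}$, and write $o$ for the trivial one. The quantities $A$, $T_v$, $\Phi_v$ and $Q_v$ are homogeneous in $c$.

Let $\Sigma$ be a finite set of valuations, and let $x=(L,\tau)$ with $L$ ample and $\tau\in\mathbb R^\Sigma$. Let $\operatorname{vol}_x(\lambda)$ be the volume of the sections of $L$ that vanish to order at least $\lambda-\tau_v$ along each $v\in\Sigma$. Put

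$$\Phi_\Sigma(x)=L^2\min\tau+\int_{\min\tau}^\infty\operatorname{vol}_x(\lambda)\,d\lambda,\qquad T_\Sigma(x)=\sup\{\lambda:\operatorname{vol}_x(\lambda)>0\}.$$

We use the pluripotential theory of [BJ1] on the Berkovich space of $M$ over the trivially valued field $\mathbb C$. Consider pairs $a=(L,f)$, where $f$ is a difference of bounded psh functions. Call $a$ *positive* if $f$ is $L$-psh.

There is a symmetric trilinear pairing $a_0a_1a_2$, which vanishes when all three functions are zero. There are also measures $a_1\wedge a_2$ of mass $L_1\cdot L_2$, which are positive when $a_1$ and $a_2$ are. They satisfy

$$(0,f)\,a_1a_2=\int f\,a_1\wedge a_2,\qquad(L_1,0)\wedge(L_2,0)=(L_1\cdot L_2)\,\delta_o,$$

and $(0,f)^2a\le0$ for positive $a$.

Let $P_x$ be the largest $L$-psh function with $P_x\le\tau$ on $\Sigma$, and put $a_x=(L,P_x)$. The function $P_x$ is concave in $x$, and $\min\tau\le P_x\le P_x(o)=T_\Sigma(x)$. It is therefore locally Lipschitz in $x$ for the sup norm. We need two further facts.

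**(N1)** We have $a_x^3=3\Phi_\Sigma(x)$ and $a_x\wedge a_x=\sum_{v\in\Sigma}\mu_v(x)\delta_v$, where $\mu_v=\partial\Phi_\Sigma/\partial\tau_v$ is continuous. If $\mu_v(x)>0$, then $P_x(v)=\tau_v$. Deleting the valuations with $\mu_v(x)=0$ does not change $P_x$.

**(N2)** Call $x$ *regular* if all $\mu_v(x)>0$. On the open set of regular points, $\sqrt{\mu_v}$ is locally concave, and

$$(a_x\wedge a_{x'})(\{v\})\ge\sqrt{\mu_v(x)\mu_v(x')}.$$

Indeed, take a model of $M\times\mathbb P^1$ on which each $v$ corresponds to a component of the central fibre. Then $a_x$ is the positive part of a big class depending affinely on $x$. Up to the multiplicity of the component, $\mu_v$ is the restricted volume along it [Li2, Theorem 1.1].

Thus (N1) expresses the differentiability and orthogonality of the volume [BFJ], together with the fact that a smaller big class of equal volume has the same positive part. Property (N2) consists of the log-concavity and the Khovanskii–Teissier inequality for restricted volumes [BFJ, ELMNP]. These results hold for arbitrary big classes. On a resolution of an orbifold, $P_x$ is the decreasing limit of the envelopes for nearby ample classes.

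### 3.2. Reduction to a single valuation

For a direction $y=(\gamma,u)$ with $u\in\mathbb R^\Sigma$, define

$$H_\Sigma(x,y)=\sup\{\,b^2a_x:\ b=(\gamma,f),\ f|_\Sigma=u\,\}.$$

**Lemma 3.2.1.** Let $x$ be regular. Then

$$H_\Sigma(x,y)=\lim_{\epsilon\to0}\frac{\Phi_\Sigma(x+\epsilon y)+\Phi_\Sigma(x-\epsilon y)-2\Phi_\Sigma(x)}{2\epsilon^2}.$$

Suppose also that $x=(1-t)x_0+tx_1$, where $x_i=(L_i,\tau_i)$ and $P_{x_i}|_\Sigma=\tau_i$. Then

$$H_\Sigma(x,y)\le(1-t)H_\Sigma(x_0,y)+tH_\Sigma(x_1,y).$$

*Proof.* Let $x'$ and $x''$ be within $O(\epsilon)$ of $x$. By (N2) and a comparison of total masses, the mass of $a_{x'}\wedge a_{x''}$ off $\Sigma$ is at most

$$\tfrac12\sum_v\Big(\sqrt{\mu_v(x')}-\sqrt{\mu_v(x'')}\Big)^2-\tfrac12(L'-L'')^2=O(\epsilon^2).\tag{3.1}$$

Put $a=a_x$, $a_\pm=a_{x\pm\epsilon y}$, $\bar a=\frac12(a_++a_-)$ and $b_\epsilon=(a_+-a_-)/2\epsilon$. Then $b_\epsilon$ is a competitor for $H_\Sigma(x,y)$, with uniformly bounded potential. Off $\Sigma$,

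$$b_\epsilon\wedge b_\epsilon=-\frac{a_+\wedge a_-}{2\epsilon^2}\le0,\tag{3.2}$$

and this measure has mass $O(1)$ there.

We have $a-\bar a=(0,g)$ with $g=O(\epsilon)$ and $g|_\Sigma=0$. So (3.1) gives $a^3-\bar a^3=O(\epsilon^3)$ and $b_\epsilon^2\bar a=b_\epsilon^2a+O(\epsilon)$. Since $a_+^3+a_-^3-2\bar a^3=6\epsilon^2b_\epsilon^2\bar a$, the difference quotient in the statement equals $b_\epsilon^2a+O(\epsilon)$.

Let $b$ be any competitor. Then $b-b_\epsilon=(0,\chi)$, where $\chi$ is uniformly bounded and vanishes on $\Sigma$. By (3.1), $b_\epsilon\wedge a$ has mass $O(\epsilon)$ off $\Sigma$. Hence

$$b^2a\le b_\epsilon^2a+2\int\chi\,b_\epsilon\wedge a=b_\epsilon^2a+O(\epsilon).$$

Thus $b_\epsilon^2a\to H_\Sigma(x,y)$, which proves the first claim.

Finally, $a-(1-t)a_{x_0}-ta_{x_1}=(0,g')$ with $g'\ge0$ and $g'|_\Sigma=0$. By (3.2),

$$b_\epsilon^2a\le(1-t)\,b_\epsilon^2a_{x_0}+t\,b_\epsilon^2a_{x_1}.$$

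Letting $\epsilon\to0$ proves the second claim. ∎

**Proposition 3.2.2.** Let $x=(L,\tau)$ be arbitrary, let $h,w\in\mathbb R^\Sigma$, and let $\kappa\ge0$. Put

$$f(z)=\Phi_\Sigma(L+z_1c_1+z_2\beta,\ \tau+z_1h+z_2w).$$

Then

$$\overline Df+\kappa\big(L^2T_\Sigma(x)-\Phi_\Sigma(x)\big)\le\max_{v\in\Sigma}\Big[Q_v(L)+2L\cdot(h_vc_1+w_v\beta)+2\kappa\Phi_v(L)\Big].$$

*Proof.* Deleting the valuations with $\mu_v(x)=0$ increases $f$ and preserves $f(0)$ and $T_\Sigma(x)$. So we may assume that $x$ is regular. Keeping $L$ fixed, define

$$\Theta_\Sigma(\tau)=H_\Sigma(x,(c_1,h))+H_\Sigma(x,(\beta,w))+\kappa H_\Sigma(x,(L,0))-\kappa\Phi_\Sigma(x).$$

The competitor $b=(L,0)$ shows that $H_\Sigma(x,(L,0))\ge L^2T_\Sigma(x)$. By Lemma 3.2.1, the left side of the desired inequality is at most $\Theta_\Sigma(\tau)$. We bound $\Theta_\Sigma$ at regular points by induction on $|\Sigma|$.

If $\Sigma=\{v\}$, then $\Phi_\Sigma=\Phi_v(L)+\tau L^2$, and $\Phi_v$ is homogeneous of degree three. Since $c_1^2+\beta^2=0$, the quantity $\Theta_\Sigma$ does not depend on $\tau$ and equals the bracket.

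If $|\Sigma|\ge2$, vary one coordinate of $\tau$ in the maximal interval on which $x$ stays regular. This interval is bounded, because $|\tau_v-\tau_{v'}|\le T_v(L)+T_{v'}(L)$ at regular points. At both endpoints we still have $P_x|_\Sigma=\tau$, and some $\mu_v$ vanishes.

By Lemma 3.2.1 and the concavity of $\Phi_\Sigma$ in $\tau$, the value $\Theta_\Sigma(\tau)$ is at most the value at one of the endpoints. At that endpoint, delete the valuations of zero mass. This preserves $a_x$ and enlarges each set of competitors, so it does not decrease $\Theta$. The induction hypothesis now applies. ∎

### 3.3. Proof of Proposition 2.1.1

Take $\Sigma=\{v\}$ and $\tau=0$, so that every point is regular. By Lemma 3.2.1, the symmetric second derivative of $\Phi_v$ exists and is convex in $L$. In particular it is continuous, so $\Phi_v$ is $C^2$ along lines. Jensen's inequality gives (2.1), which proves (i).

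The competitors $(c_1,0)$ and $(\beta,0)$ give $Q_v\ge(c_1^2+\beta^2)T_v=0$. The upper bound in (ii) follows from (2.1), and the Lipschitz bound then follows from convexity.

For (iii), take $b=(c_1,f)$ with $f(v')=\max(v(D)-v'(D),0)$. This pair is positive and $f(v)=0$. Since $P_x\ge0$,

$$Q_v(\alpha)\ge b^2(\alpha,0)=\int f\,\big((c_1,0)+b\big)\wedge(\alpha,0)\ge\bar c\,f(o)=\bar c\,v(D).\qquad∎$$

## 4. Geodesics, a Moser–Trudinger inequality and proof of Theorem 1(b)

### 4.1. Analytic preliminaries

For a Kähler form $\omega$, write $\omega_\varphi=\omega+dd^c\varphi$ and

$$E(\varphi)=\tfrac13\int\varphi\,(\omega^2+\omega\wedge\omega_\varphi+\omega_\varphi^2).$$

For bounded $\omega$-psh functions,

$$\int(\psi-\varphi)\,\omega_\psi^2\le E(\psi)-E(\varphi)\le\int(\psi-\varphi)\,\omega_\varphi^2.\tag{4.1}$$

The energy $E$ is upper semicontinuous in $L^1$. If a sequence converges in $L^1$ and its energies converge to that of the limit, then its Monge–Ampère measures converge weakly [BBEGZ].

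A *subgeodesic* is a family $\psi_t$ of bounded functions, uniformly Lipschitz in $t$, such that $\psi_{-\log|\zeta|^2}$ is $\omega$-psh on the product of $M$ with an annulus. A *geodesic* is the largest subgeodesic with given endpoints, and $E$ is affine along it. A *ray* is a subgeodesic on $[0,\infty)$ with $\psi_0=0$.

For a ray $\psi$, let $\psi(v)$ be minus its generic Lelong number along the Gauss extension of $v$ to $M\times\mathbb C$ [BBJ]. Concretely, let $v=\operatorname{ord}_Y$ and let $y$ be a local equation of $Y$. Then $\psi(v)$ is the slope at infinity of the supremum of $\psi_t$ over the tube $\{|y|^2\le e^{-t}\}$ near a general point of $Y$. The mean over the tube has the same slope, and the volume of the tube is comparable to $e^{-A(v)t}$. The map $\psi\mapsto\psi(v)$ is monotone and commutes with sums and maxima.

We use the following consequence of the Ross–Witt Nyström correspondence [RW], [DDL], [DX, Theorem 3.7].

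**(R)** There is a largest ray $\psi$ with $\psi(v)\le\tau_v$ for all $v\in\Sigma$. It is a geodesic. With $x=([\omega],\tau)$, it satisfies $E(\psi_t)=t\,\Phi_\Sigma(x)$ and $\sup\psi_t=t\,T_\Sigma(x)$. If $\Sigma=\{v\}$ and $\tau=0$, its initial velocity $f$ takes values in $[0,T_v]$. In that case, by [DT], the set $\{f\ge\lambda\}$ has $\omega^2$-measure $\operatorname{vol}_x(\lambda)$ for $0<\lambda<T_v$.

The next lemma is a form of the valuative criterion for integrability; compare [BBJ, DZ].

**Lemma 4.1.1.** Let $U$ and $W$ be rays, possibly for different Kähler forms. If $\inf_v\big(A(v)+W(v)-U(v)\big)>0$, then

$$\int_0^\infty\!\!\int_Me^{U_t-W_t}\,\omega^2\,dt<\infty.$$

*Proof.* After subtracting $Ct$ from both, we may regard $U$ and $W$ as quasi-psh functions near $M\times\{0\}$. Let $U_n=\frac1n\log|\mathcal J(nU)|^2$, where $\mathcal J$ is the multiplier ideal, and define $W_n$ likewise. By Demailly's approximation theorem:

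- $U\le U_n+O(1)$ and $e^{W_n-W}\in L^n_{\rm loc}$;
- $U_n(v)\le U(v)+(A(v)+1)/n$ and $W_n(v)\ge W(v)$.

By Hölder's inequality, it suffices to show that $e^{U_n-W_n}|\zeta|^{-2}\in L^{n/(n-1)}_{\rm loc}$. On a $\mathbb C^*$-equivariant log resolution, this follows from the inequalities

$$(1-2/n)(A(v)+1)-1+W(v)-U(v)>0.$$

They hold for large $n$, since $W(v)-U(v)$ is bounded. ∎

### 4.2. A volume inequality along geodesics

Let $\eta$ be a closed real $(1,1)$-form and let $k\ge0$. Assume that

$$\rho(\omega)-\eta+k\omega\ge0.$$

Let $\psi$ and $\psi'$ be subgeodesics for the Kähler forms $\omega$ and $\omega+\sigma\eta$, where $\sigma>0$. For $a\in\mathbb R$, consider the inequality

$$\omega_{\psi_t}^2\le\nu_t:=\exp\Big(at+k\psi_t+\frac{\psi_t-\psi_t'}\sigma\Big)\,\omega^2.\tag{4.2}$$

**Lemma 4.2.1.** Inequality (4.2) holds for all $t$ in each of the following cases.

(i) $\psi$ is a geodesic segment, and (4.2) holds at its endpoints.

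(ii) $k=0$ and $a=A(v)$, and $\psi$, $\psi'$ are the largest rays with $\psi(v)\le0$, $\psi'(v)\le0$.

*Proof.* For large $n$, let $\phi_t$ be the bounded solution of

$$\omega_{\phi_t}^2=e^{n(\phi_t-\psi_t)}\nu_t=e^{n\phi_t-W_t}\omega^2,\qquad W_t=\Big(n-k-\frac1\sigma\Big)\psi_t+\frac{\psi_t'}\sigma-at.$$

By the comparison principle, $\phi$ is Lipschitz in $t$. On the total space,

$$n\omega+\rho(\omega)+dd^cW=\Big(n-k-\frac1\sigma\Big)\omega_\psi+\frac1\sigma(\omega+\sigma\eta+dd^c\psi')+\big(\rho(\omega)-\eta+k\omega\big)\ge0.$$

The forms $\omega_{\phi_t}$ are the fibrewise Kähler–Einstein metrics twisted by this positive current. When the twist is smooth and semipositive, such metrics glue to a semipositive form [Pă, §3.2]. Approximating $W$ from above by smooth functions on smaller annuli, we conclude that $\phi$ is a subgeodesic.

We claim that $\phi\le\psi$. In case (i), this holds at the endpoints by the comparison principle, and hence everywhere.

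In case (ii), $\phi$ is a ray and $\int e^{n\phi_t-W_t}\omega^2$ is constant. On the tube around $Y$ we have $W_t\le-A(v)t+o(t)$. So the mean of $e^{n\phi_t}$ over the tube is at most $e^{o(t)}$. Jensen's inequality gives $\phi(v)\le0$, and the maximality of $\psi$ proves the claim.

It follows that $\omega_{\phi_t}^2=g\,\nu_t$ with $g\le1$. By (4.1),

$$0\ge E(\phi_t)-E(\psi_t)\ge\frac1n\int g\log g\;\nu_t\ge-\frac Cn.$$

Thus $\omega_{\phi_t}^2\to\omega_{\psi_t}^2$ as $n\to\infty$, and (4.2) follows. ∎

### 4.3. The first variation

**Proposition 4.3.1.** Let $\eta$ and $\theta$ be closed, with $\eta\wedge\omega=r\omega^2$, $r>0$ and $\theta\wedge\omega=0$. For small $z$, let $\psi^z$ be geodesics issuing from $0$ for the forms $\omega+z_1\eta+z_2\theta$. Assume that they are uniformly Lipschitz and concave in $z$, and write $E(\psi^z_t)=t\,e(z)$.

Suppose that (4.2) holds with $\psi=\psi^0$ and $\psi'=\psi^{\sigma e_1}$ for all small $\sigma$. Let $f$ be the initial velocity of $\psi^0$. Then

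$$\overline De\le\int f\,\big(\eta^2+\theta^2-4\,dd^cr\wedge\omega\big)+2\int(a+kf)\,r\,\omega^2.$$

*Proof.* The initial velocities $f^z$ are bounded and concave in $z$, so $|f^z-f|\le C|z|$. By (4.1),

$$e(z)\le\int f^z(\omega+z_1\eta+z_2\theta)^2.$$

By (4.2), $\omega_{\psi_t}^2\le e^{Ct}\omega^2$. The two measures have equal mass, so they differ by $O(t)$ in total variation. It follows that $e(0)=\int f\omega^2$ and that $\int d\psi_t\wedge d^c\psi_t\wedge\omega=O(t^2)$.

For smooth $\chi\ge0$ we have

$$\int\chi\,(\omega_{\psi_t}^2-\omega^2)=2\int\psi_t\,dd^c\chi\wedge\omega-\int d\psi_t\wedge d^c\psi_t\wedge dd^c\chi.$$

Differentiating (4.2) at $t=0$ therefore gives

$$2\int f\,dd^c\chi\wedge\omega\le\int\chi\Big(a+kf-\frac{f^{\sigma e_1}-f}\sigma\Big)\omega^2.\tag{4.3}$$

Now use $f^{-z}\le2f-f^z$, which follows from concavity. In the direction $e_2$,

$$e(\epsilon e_2)+e(-\epsilon e_2)-2e(0)\le2\epsilon^2\int f\theta^2+O(\epsilon^3).$$

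In the direction $e_1$, as soon as $2\epsilon r<1$,

$$e(\epsilon e_1)+e(-\epsilon e_1)-2e(0)\le4\epsilon\int(f^{\epsilon e_1}-f)\,r\,\omega^2+2\epsilon^2\int f\eta^2+O(\epsilon^3).$$

Add these two inequalities and apply (4.3) with $\chi=r$ and $\sigma=\epsilon$. ∎

### 4.4. Proof of Theorem 1(b)

Let $\omega\in\alpha$ be any metric with $r>0$. Take $\eta=\rho(\omega)$ and $\theta$ harmonic, and let $\psi^z$ be the largest rays with $\psi^z(v)\le0$. They are concave in $z$ by maximality. Write $f_{v,\omega}$ for the initial velocity of $\psi^0$. By (R), Lemma 4.2.1(ii) and Proposition 4.3.1,

$$2\bar c\,A(v)-Q_v(\alpha)\ge-\int f_{v,\omega}\,Z(\omega).\tag{4.4}$$

If $\omega$ is a solution, this gives $\delta\ge1$.

Suppose now that $\omega$ is a solution and $\delta=1$. Choose $v_j$ with $A(v_j)=1$ and $Q_{v_j}(\alpha)\to2\bar c$. By Proposition 2.1.1(ii), the numbers $T_j=T_{v_j}(\alpha)$ stay in a compact subset of $(0,\infty)$. The functions $f_j=f_{v_j,\omega}$ are uniformly bounded, and $\Delta f_j\le C$ by (4.3). So a subsequence converges in $L^1$ to some $f$.

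The limit $f$ is not constant. Indeed, the mean of $f_j$ is $\Phi_{v_j}/V\le\frac23T_j$. On the other hand, by (R) and the concavity of $\sqrt{\operatorname{vol}}$, the set $\{f_j\ge\frac56T_j\}$ has measure at least $V/36$.

Let $\omega'=\omega+\epsilon\,dd^c\chi$ with $\chi$ smooth. Then $(1-C|\epsilon|)\omega\le\omega'\le(1+C|\epsilon|)\omega$. Maximal rays are monotone and homogeneous in the Kähler form, so $|f_{v_j,\omega'}-f_j|\le C|\epsilon|$.

Write $Z(\omega')=\epsilon\,(\mathbb S\chi)\,\omega^2+O(\epsilon^2)$. Applying (4.4) to $\omega'$ and letting $j\to\infty$ gives

$$\epsilon\int f\,(\mathbb S\chi)\,\omega^2\ge-C\epsilon^2.$$

Hence $f$ is orthogonal to the range of $\mathbb S$.

At a solution, $\mathbb S$ is elliptic and self-adjoint, and its kernel consists of the functions with holomorphic gradient; see [ALL, §7] and [ALLR, §4.2]. So $f$ is smooth, and $\nabla^{1,0}f$ is a non-zero holomorphic vector field. ∎

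### 4.5. The Moser–Trudinger inequality

Fix a Kähler form $\omega_0\in\alpha$, its Ricci form $\rho_0$, and a closed form $\theta_0\in\beta$. From now on $\omega_\varphi=\omega_0+dd^c\varphi$. For $u=(h,w)\in C^\infty(M,\mathbb R^2)$, put

$$\gamma_u=(\rho_0+dd^ch,\ \theta_0+dd^cw).$$

Products of $\mathbb R^2$-valued objects are scalar products. In particular, $\gamma_u^2$ is exact. Define

$$G(\varphi,u)=\int\big(du\wedge d^cu-2u\cdot\gamma_0\big)\wedge\omega_\varphi-\int\varphi\,\gamma_0^2,\qquad\mathcal N(u)=\sup_\varphi G(\varphi,u),$$

where $\varphi$ ranges over Kähler potentials. Adding a constant $c$ to $h$ lowers $G$ by $2\bar cc$. Integration by parts gives

$$G(\psi,u)-G(\varphi,u)=-\int(\psi-\varphi)\,\gamma_u^2,\qquad G(\varphi,u)=-\tfrac12\Delta_z\big|_{z=0}E_z(\varphi+z\cdot u).\tag{4.5}$$

Here $E_z$ is the energy for the form $\omega_z=\omega_0+z\cdot\gamma_0$.

**Theorem 4.5.1.** If $\delta>1$, there is $\kappa>0$ with the following property. Let $\varphi_j$ be Kähler potentials with $\sup\varphi_j=0$, and let $u_j=(h_j,w_j)$ be smooth. Suppose that $L_j\to\infty$ and

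$$\omega_{\varphi_j}^2\le e^{-h_j}\omega_0^2,\qquad\|\varphi_j\|_\infty+\|u_j\|_\infty=O(L_j).$$

Then $\mathcal N(u_j)+\kappa E(\varphi_j)\ge-o(L_j)$.

*Proof.* Since $\Phi_v\le CA(v)$, we can fix $\kappa>0$ such that

$$Q_v(\alpha)+2\kappa\Phi_v(\alpha)\le2\bar c\,A(v)\quad\text{for all }v.\tag{4.6}$$

We have $\mathcal N(u_j)\ge G(0,u_j)\ge-CL_j$. Passing to a subsequence, we may assume that $\mathcal N(u_j)/L_j$ has a finite limit $\mathfrak n$. The parameter $z$ ranges over a small fixed disc on which $\omega_z\ge\frac12\omega_0$.

*Step 1: a concave family of potentials.* We drop the index $j$. For $n$ large, depending on $j$, solve

$$\varpi^2=e^{n(\varphi^z-\varphi-z\cdot u)}\omega_\varphi^2,\qquad\varpi=\omega_z+dd^c\varphi^z.$$

Then $\varphi^0=\varphi$. By the maximum principle and the concavity of $\log\det$, the family $\varphi^z$ is concave in $z$ and satisfies

$$-CL\le\varphi^z\le\varphi+z\cdot u+1.$$

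Let $\dot\varphi=\nabla_z\varphi^z$. Differentiate the equation once, and differentiate the total mass $\alpha_z^2$ twice. This gives

$$2\gamma_{\dot\varphi}\wedge\varpi=n(\dot\varphi-u)\,\varpi^2,\qquad\int\Delta_z\varphi^z\,\varpi^2=-nI,\qquad I:=\int|\dot\varphi-u|^2\varpi^2.$$

Let $G_z$ be defined like $G$, with $\omega_z$ in place of $\omega_0$. It is convex in its second argument, so $G_z(\varphi^z,u)\ge G_z(\varphi^z,\dot\varphi)+nI$. Hence

$$\tfrac12\Delta_zE_z(\varphi^z)=-G_z(\varphi^z,\dot\varphi)-\tfrac n2I\ge-G_z(\varphi^z,u)\ge-\mathcal N(u)-C|z|L.$$

For the last inequality, add to $\varpi$ the positive form $C|z|\omega_0-z\cdot\gamma_0$. The sum lies in the class $(1+C|z|)\alpha$.

Along a subsequence, $E_z(\varphi_j^z)/L_j$ converges uniformly to a function $p(z)$. For small $\epsilon$,

$$\operatorname*{avg}_{|z|=\epsilon}p-p(0)\ge-\tfrac{\epsilon^2}2(\mathfrak n+C\epsilon).\tag{4.7}$$

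We must show that $\mathfrak n+\kappa p(0)\ge0$.

*Step 2: limit rays.* Join $0$ to $\varphi_j^z$ by a geodesic on $[0,L_j]$. These geodesics are concave in $z$ and bounded by $Ct$, hence $Ct$-Lipschitz in $z$ on a smaller disc. A subsequence converges in $L^1$, for all $z$ and $t$, to rays $\psi^z$ with the same properties. By semicontinuity, $E_z(\psi^z_t)\ge t\,p(z)$. Put $\psi=\psi^0$. Since $\sup\varphi_j=0$, we have $\sup\psi_t=0$.

Apply Lemma 4.2.1(i) to the segments, with $\eta=\rho_0$, $k=0$ and $a=1/(\sigma L_j)$. Its hypothesis holds because $\varphi_j^{\sigma e_1}\le\varphi_j+\sigma h_j+1$.

For fixed $t$, the Monge–Ampère densities of the segments with $z=0$ are therefore uniformly bounded. By (4.1), their energies converge to $E(\psi_t)$. In the limit,

$$E(\psi_t)=t\,p(0),\qquad\omega_{\psi_t}^2\le e^{(\psi_t-\psi_t^{\sigma e_1})/\sigma}\,\omega_0^2\quad\text{for all small }\sigma>0.\tag{4.8}$$

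*Step 3: a finite set of valuations.* Fix a small $\epsilon$ and put $\sigma=\epsilon^3$. Below, $C$ does not depend on $\epsilon$. Define

$$\mathcal G=\Big\{v:\ A(v)+\frac{\psi^{\sigma e_1}(v)-\psi(v)}\sigma\le\sigma\Big\}.$$

We have $A\le C$ on $\mathcal G$. The set $\mathcal G$ is non-empty, since otherwise Lemma 4.1.1 would contradict (4.8).

For finite $\Sigma\subset\mathcal G$, take the largest ray lying below $\psi$ on $\Sigma$. These rays decrease with $\Sigma$ to a ray $\xi\ge\psi$. It satisfies $\xi(v)=\psi(v)$ on $\mathcal G$ and

$$E(\xi_t)=t\inf_\Sigma\Phi_\Sigma(\alpha,\psi|_\Sigma).$$

For a large number $n$, put

$$U=\psi/\sigma+n\xi,\qquad W=\psi^{\sigma e_1}/\sigma+n\max(\psi+\sigma t,\xi).$$

Then $A+W-U\ge\sigma$ on all valuations. Off $\mathcal G$ this holds by definition, and on $\mathcal G$ it holds because $A+W-U\ge n\sigma-C$.

On the set $\{\xi_t>\psi_t+\sigma t\}$, (4.8) reads $\omega_{\psi_t}^2\le e^{U_t-W_t}\omega_0^2$. By Lemma 4.1.1, the $\omega_{\psi_t}^2$-measure of this set tends to zero along a sequence $t\to\infty$. So (4.1) gives $E(\xi_t)-E(\psi_t)\le V\sigma t+o(t)$ along that sequence. Thus some finite $\Sigma\subset\mathcal G$ satisfies

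$$\Phi_\Sigma(\alpha,\psi|_\Sigma)\le p(0)+C\sigma.$$

*Step 4: conclusion.* For $v\in\Sigma$, let $u_v=(h_v,w_v)$ be a supergradient of the concave function $z\mapsto\psi^z(v)$ at $\sigma e_1$. Put $\tau_v=\psi^{\sigma e_1}(v)-\sigma h_v$. Then

$$\psi^z(v)\le\tau_v+z\cdot u_v,\qquad|u_v|\le C,\qquad h_v\le-A(v)+\sigma,\qquad0\le\tau_v-\psi(v)\le C\sigma.$$

Let $x(z)=(\alpha_z,\tau+z\cdot u)$ and $f(z)=\Phi_\Sigma(x(z))$. By (R) and Step 3,

$$f\ge p,\qquad f(0)\le p(0)+C\epsilon^3,\qquad T_\Sigma(x(0))\ge0.$$

The functions $P_{x(z)}$ are concave in $z$ and bounded by $C$. So $f$ and $T_\Sigma(x(\cdot))$ are $C$-Lipschitz.

Apply Proposition 3.2.2 at $x(z)$, for $|z|\le\epsilon$. By Proposition 2.1.1(ii), (4.6) and $\alpha\cdot\beta=0$, its right side is at most $C\epsilon$. Hence

$$\overline D\big(f(z+\cdot)\big)\le\kappa p(0)+C\epsilon\quad\text{for all }|z|\le\epsilon.$$

Comparing with harmonic functions by the minimum principle, we get

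$$\operatorname*{avg}_{|z|=\epsilon}f-f(0)\le\tfrac{\epsilon^2}2\big(\kappa p(0)+C\epsilon\big).$$

Together with (4.7), this gives $\mathfrak n+\kappa p(0)\ge-C\epsilon$. Let $\epsilon\to0$. ∎

## 5. A priori estimates and proof of Theorem 1(a)

### 5.1. The continuity path

Fix $k_0\geq 0$ with $\rho_0+k_0\omega_0>0$. For $s\in[0,1]$, put $k=(1-s)k_0$. Writing $\omega=\omega_\varphi$ and $\gamma_u=(\eta,\theta)$, consider the system

$$\omega^2=e^{-sh+k\varphi}\omega_0^2,\qquad\eta\wedge\omega=r\,\omega^2,\qquad\theta\wedge\omega=0,\qquad4\,dd^cr\wedge\omega=s\,\gamma_u^2,\qquad r>0.\tag{5.1}$$

At $s=1$ this is (1.1). In general,

$$\rho(\omega)-s\eta+k\omega=(1-s)(\rho_0+k_0\omega_0)\ge0,\qquad\Delta r\le sr^2.\tag{5.2}$$

We normalize $\sup\varphi=0$ and $\int w\,\omega^2=0$, and put

$$F=\log\frac{\omega^2}{\omega_0^2},\qquad\Lambda=1+\sup F,\qquad m=-\inf\varphi,\qquad\mu=\frac{\omega^2}V,\qquad\mathcal E=\int F\,d\mu.$$

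In §§5.1–5.3 we take $s>0$, and $C$ is independent of $s$ and of the solution. Fix $\alpha_0>0$ such that $\int e^{-\alpha_0\psi}\omega_0^2\le C$ for all $\omega_0$-psh functions $\psi$ with $\sup\psi=0$.

The first lemma holds for any Kähler potential.

**Lemma 5.1.1.** (i) We have $m\le C\Lambda$.

(ii) Let $0<q\le\frac12$. If $\Delta f\ge-1$ and $\mu(f>f_0)\le q$, then $\sup f\le f_0+C\sqrt q\,|\log q|\,\Lambda$.

*Proof.* (i) The set $\{\varphi<-B\Lambda\}$ has volume at most $Ce^{-\alpha_0B\Lambda}$. For a large fixed $B$, we can therefore find a Kähler potential $\psi$ whose density is bounded in $L^2$ and exceeds $e^\Lambda$ on $\{\varphi\le-2B\Lambda\}$. By Kołodziej's estimate [EGZ], $\operatorname{osc}\psi\le C$. At a minimum of $\varphi-\psi$ we have $\omega^2\ge\omega_\psi^2$, so $\varphi>-2B\Lambda$ there.

(ii) Solve $\omega_\psi^2=g\,\omega^2$, where $g$ is smooth, $0<g\le2/q$, and $g\ge3/(4q)$ on $\{f\ge f_0+\epsilon\}$. On this set,

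$$\Delta(\psi-\varphi)\ge2\sqrt g-2>\frac1{4\sqrt q}.$$

So $f+4\sqrt q\,(\psi-\varphi)$ attains its maximum elsewhere. Apply (i) to $\psi$ and to $\varphi$. ∎

**Lemma 5.1.2.** For a solution of (5.1),

$$\|u\|_\infty\le C\Lambda/s,\qquad r\ge1/(C\Lambda),\qquad s\,\mathcal N(u)\le2\bar c\,km+4\bar c.$$

*Proof.* Let $h_1$ solve $(\rho_0+dd^ch_1)\wedge\omega=c\,\omega^2$, where $c=\bar c/V$. We have $\Delta(-\varphi)=\operatorname{tr}_\omega\omega_0-2$. Thus $\Delta(f-C\varphi)\ge-C$ for each of $f=\pm w,\ \pm h_1,\ sh$.

Lemma 5.1.1 with $q=\frac12$ now bounds the oscillations of $w$ and $h_1$ by $C\Lambda$. Since $sh=k\varphi-F$ and $\mu(F<-1)<\frac12$, it also gives $|sh|\le C\Lambda$.

Let $0<\epsilon\le c/4$. At a minimum of $r+\epsilon s(h-h_1)$, (5.2) gives $r^2+2\epsilon(r-c)\ge0$, so $r\ge\sqrt{\epsilon c}$ there. Hence $r\ge\sqrt{\epsilon c}-C\epsilon\Lambda$ everywhere. Taking $\epsilon$ to be a small multiple of $\Lambda^{-2}$ proves the second bound.

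By (4.5) and (5.1), every Kähler potential $\psi$ satisfies

$$s\,G(\psi,u)-s\,G(\varphi,u)=-4\int r\,(\omega_\psi-\omega)\wedge\omega\le4\bar c.$$

It remains to bound $G(\varphi,u)$. Use $\omega+s\,z\cdot\gamma_u$ as reference forms, and let $\psi^z$ be the geodesic on $[0,1]$ from $0$ to $-\varphi-s\,z\cdot u$.

Inequality (4.2), with $s\eta$ in place of $\eta$ and $a=0$, is an equality at both endpoints. By (5.2) and Lemma 4.2.1(i), it holds throughout. By (4.5), the slopes $e(z)$ satisfy $\overline De=s^2G(\varphi,u)$. The initial velocity satisfies $f\le-\varphi\le m$.

Apply Proposition 4.3.1 to $(s\eta,s\theta)$. Its first integral vanishes by (5.1), so $s^2G(\varphi,u)\le2ks\bar c\,m$. ∎

### 5.2. A Hermite–Einstein structure

Put

$$\Pi=4sr,\qquad U=s(h+iw),\qquad\Gamma=s(\eta+i\theta),\qquad\Gamma^*=s(\eta-i\theta).$$

Then (5.1) gives $\operatorname{tr}_\omega\Gamma=\Pi/2$ and $dd^c\Pi\wedge\omega=\Gamma\wedge\Gamma^*$. The latter means $\Delta\Pi=\frac14\Pi^2-|\Gamma|^2$.

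We work in holomorphic coordinates and omit the factor $\frac i{2\pi}$ from the components of $(1,1)$-forms. Subscripts on functions denote derivatives, and $\varepsilon^{ij}$ is the alternating symbol. On $\mathcal S=\Lambda^{0,0}\oplus\Lambda^{1,0}\oplus\Lambda^{2,0}$, define

$$B_{\bar l}(f,\xi,\zeta)=\Big(0,\ \Gamma_{j\bar l}\,f,\ \varepsilon^{ij}\big(\Gamma^*_{i\bar l}\,\xi_j-\Pi_i\,g_{j\bar l}\,f\big)\Big),$$

$$\mathbf h=e^{F/2}\big(\Pi|f|^2+|\xi|_\omega^2+\Pi^{-1}|\zeta|_\omega^2\big).$$

The equation $dd^c\Pi\wedge\omega=\Gamma\wedge\Gamma^*$ says that $\bar\partial+B$ is a holomorphic structure.

**Lemma 5.2.1.** The mean curvature $\mathcal K$ of $\mathbf h$ satisfies $|\mathcal K|\le C(1+\operatorname{tr}_\omega\omega_0)$.

*Proof.* Let $\nabla$ be the Chern connection of the direct sum. In normal coordinates,

$$\mathcal K=\mathcal K_\nabla+\sum_l\Big(\nabla_lB_{\bar l}+(\nabla_lB_{\bar l})^\dagger+[B_{\bar l},B_{\bar l}^\dagger]\Big).$$

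Write $\equiv$ for equality up to $O(1+\operatorname{tr}_\omega\omega_0)$. By (5.2), $\rho\equiv s\eta$ and $-\frac12\Delta F\equiv\frac14\Pi$.

Put $X=|\Gamma|^2/\Pi+|\partial\Pi|^2/\Pi^2$, so that $\Delta\log\Pi+X=\frac14\Pi$. The diagonal blocks are

$$\begin{aligned}\mathcal K^{00}&=-\tfrac12\Delta F-\Delta\log\Pi-X\equiv0,\\ \mathcal K^{22}&=-\tfrac12\Delta F-\operatorname{tr}\rho+\Delta\log\Pi+X\equiv0,\\ \mathcal K^{11}&=-\tfrac12\Delta F-\rho+\Pi^{-1}\big(\Gamma\Gamma^*+\Gamma^*\Gamma-|\Gamma|^2\big)\equiv0.\end{aligned}$$

In the last line, the final term equals $s\eta-\frac14\Pi$ by the Cayley–Hamilton theorem.

Since $\Gamma$ is closed, $\nabla_l\Gamma_{j\bar l}=\frac12\Pi_j$, and the same holds for $\Gamma^*$. The lower triangular blocks are therefore

$$\begin{aligned}\mathcal K^{10}_j&=\Big(\tfrac12\Pi_j-\frac{\Gamma_{j\bar l}\Pi_l}\Pi\Big)+\frac{\Gamma_{j\bar l}\Pi_l-(\operatorname{tr}\Gamma)\,\Pi_j}\Pi=0,\\ \mathcal K^{21,j}&=\varepsilon^{ij}\Big(\tfrac12\Pi_i-\frac{\Gamma^*_{i\bar l}\Pi_l}\Pi\Big)-\frac{\varepsilon^{il}\,\Pi_i\,\Gamma^*_{l\bar j}}\Pi=0,\\ \mathcal K^{20}&=-\varepsilon^{il}\Big(\Pi_{il}-\frac{2\Pi_i\Pi_l}\Pi\Big)=0.\end{aligned}$$

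The second line uses the identity $\varepsilon^{ij}S_{il}p_l+\varepsilon^{il}p_iS_{lj}=(\operatorname{tr}S)\,\varepsilon^{ij}p_i$ for $2\times2$ matrices $S$. The remaining blocks are the adjoints of these. ∎

**Proposition 5.2.2.** We have $\Lambda\le C(1+\mathcal E)$. Moreover, a bound on $\Lambda$ gives bounds on $\omega^{-1}$ and on all derivatives of $\varphi$, $u$ and $r$, with $u$ taken modulo constants.

*Proof.* We first identify $\bar\partial+B$ with a holomorphic structure that depends only on $s$. Let $p$ solve $dd^cp\wedge\omega_0=\gamma_0^2$. Define $B_0$ like $B$, replacing $\Gamma$, $\Pi$, $\omega$ by $\Gamma_0=s(\rho_0+i\theta_0)$, $s^2p$, $\omega_0$. The real form

$$\Xi=\Pi\,\omega+\tfrac i{2\pi}\partial\bar U\wedge\bar\partial U-\bar U\Gamma_0-U\Gamma_0^*-s^2p\,\omega_0$$

is $dd^c$-closed. Since $H^{2,1}(M)=H^{2,0}(M)=0$, there is a unique $(2,0)$-form $b$ with $b_{\bar l}=-\varepsilon^{ij}\partial_i\Xi_{j\bar l}$. Direct substitution shows that

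$$(f,\xi,\zeta)\mapsto\big(f,\ \xi_j+U_jf,\ \zeta+\varepsilon^{ij}(\partial_i\bar U)\xi_j+bf\big)$$

carries $\bar\partial+B$ to $\bar\partial+B_0$.

The metric $\mathbf h_0=s|f|^2+|\xi|_{\omega_0}^2+s^{-1}|\zeta|_{\omega_0}^2$ has curvature for $\bar\partial+B_0$ bounded uniformly in $s$. Let $\mathcal Y$ be the trace of $\mathbf h$ with respect to $\mathbf h_0$ under this isomorphism. The standard inequality for two Hermitian metrics on a holomorphic bundle, together with Lemma 5.2.1, gives $\Delta\log\mathcal Y\ge-C(1+\operatorname{tr}_\omega\omega_0)$. Hence

$$\Delta(\log\mathcal Y-C\varphi)\ge-C.\tag{5.3}$$

From the definitions,

$$\mathcal Y\ge C^{-1}e^{F/2}(r+\operatorname{tr}_\omega\omega_0).\tag{5.4}$$

Also, $\mathcal Y$ is bounded above by a fixed polynomial in

$$e^{\pm F/2},\qquad r^{\pm1},\qquad\operatorname{tr}_\omega\omega_0,\qquad s|\partial u|_\omega^2,\qquad|b|_{\omega_0}/s.$$

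We estimate these quantities outside a set of small $\mu$-measure.

- The functions $e^{-F}$, $r$ and $\operatorname{tr}_\omega\omega_0$ have bounded $\mu$-integrals, and $r^{-1}\le C\Lambda$.
- The $\mu$-integrals of $\max(F,0)$ and of $-\varphi$ are at most $C(1+\mathcal E)$.
- We have $\int du\wedge d^cu\wedge\omega=\int u\cdot(\gamma_0-\gamma_u)\wedge\omega\le C\Lambda/s$. So $s|\partial u|_\omega^2$ has $\mu$-integral at most $C\Lambda$.

To estimate $b$, note that $\Xi\ge-Cs\Lambda\,\omega_0$ and $\int\Xi\wedge\omega_0=\int\Xi\wedge\omega\le Cs\Lambda$. Thus $\|\Xi\|_{L^1(\omega_0)}\le Cs\Lambda$. The map $\Xi\mapsto b$ is a pseudodifferential operator of order zero, so it has weak type $(1,1)$. The set $\{|b|_{\omega_0}>\lambda s\Lambda\}$ therefore has $\omega_0$-volume at most $C/\lambda$. By the entropy inequality, its $\mu$-measure is at most $C(1+\mathcal E)/\log\lambda$.

Consequently, for each $q$,

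$$\log\mathcal Y-C\varphi\le C_q(1+\mathcal E+\log\Lambda)$$

outside a set of $\mu$-measure $q$. By (5.3) and Lemma 5.1.1(ii),

$$\sup\log\mathcal Y\le C_q(1+\mathcal E+\log\Lambda)+C\sqrt q\,|\log q|\,\Lambda.$$

By (5.4) and the lower bound on $r$, we also have $\Lambda\le2\sup\log\mathcal Y+2\log\Lambda+C$. Choosing $q$ small proves the first claim.

If $\Lambda$ is bounded, so are $\mathcal Y$ and $F=k\varphi-sh$. By (5.4), $r$ is bounded and $\omega$ is uniformly equivalent to $\omega_0$. Then $\Delta u$ is bounded, so $u$ modulo constants is bounded in a Hölder norm by the Krylov–Safonov estimate. The same then holds for $F$.

By [Wa], $\varphi$ is bounded in $C^{2,\nu}$ for some $\nu>0$. The linear equations in (5.1) now bound $u$, and then $r$, in every $W^{2,p}$. Schauder estimates give the rest. ∎

### 5.3. The uniform estimate

**Proposition 5.3.1.** If $\delta>1$, then $\Lambda$ is bounded over all solutions of (5.1).

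*Proof.* Suppose that $\Lambda\to\infty$ along a sequence of solutions.

*Step 1: $m=o(\Lambda)$.* Otherwise $m\ge c\Lambda$ along a subsequence. Fix a small $\epsilon>0$. By Lemma 5.1.1(ii) applied to $-\varphi/2$, the set $\{\varphi<-m+\epsilon\Lambda\}$ has $\mu$-measure at least some $q(\epsilon)>0$.

The part of this set where $F\le\alpha_0m/2$ has $\mu$-measure at most $Ce^{\alpha_0m/2-\alpha_0(m-\epsilon\Lambda)}$, which tends to zero. So

$$W=\{\varphi<-m+\epsilon\Lambda,\ F>\alpha_0m/2\}$$

has $\mu$-measure at least $q(\epsilon)/2$. On $W$ we have $-h=(F-k\varphi)/s\ge F+\ell$, where

$$s\ell=(1-s)\alpha_0m/2+k(m-\epsilon\Lambda).$$

Solve $\omega_{\varphi'}^2=g\,\omega^2$ with $\sup\varphi'=0$. Here $g$ is smooth and positive, $g\le C_\epsilon$, and $g$ is so small off $W$ that $\int_Wg\,d\mu\ge\frac23$ and

$$\omega_{\varphi'}^2\le C_\epsilon e^{-h-\ell}\omega_0^2\quad\text{everywhere}.$$

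We claim that $-E(\varphi')\ge c'm-C$, with $c'>0$ independent of $\epsilon$. For $0<t<1$, the measure $\omega_{t\varphi}^2-(1-t)^2\omega_0^2$ is positive, with mass at most $2tV$. So $E(t\varphi)\ge-C-2t^2Vm$ by (4.1).

On the other hand, $\int\varphi'\omega_{\varphi'}^2\ge3E(\varphi')$, and $\varphi\le-m/2$ on $W$. So (4.1) also gives

$$E(t\varphi)\le E(\varphi')+\int(t\varphi-\varphi')\,\omega_{\varphi'}^2\le-2E(\varphi')-tVm/3.$$

Taking $t=1/12$ proves the claim.

Apply Theorem 4.5.1 to $\varphi'$ and $(h+\ell-\log C_\epsilon,\ w)$, with $L=\Lambda/s$. After multiplying by $s$, we obtain

$$s\,\mathcal N(u)-2\bar c\,s\ell\ge s\kappa c'm-o(\Lambda).$$

By Lemma 5.1.2, this implies

$$2\bar c\,k\epsilon\Lambda\ge\big(\bar c\,\alpha_0(1-s)+\kappa c's\big)m-o(\Lambda).$$

For small $\epsilon$, this contradicts $m\ge c\Lambda$.

*Step 2: $\mathcal E=o(\Lambda)$.* Let $\bar h=V^{-1}\int h\,\omega_0^2$. By the Poincaré inequality and $\alpha\cdot\beta=0$,

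$$\mathcal N(u)\ge G(0,u)\ge\tfrac12\int du\wedge d^cu\wedge\omega_0-2\bar c\,\bar h-C.$$

With Lemma 5.1.2 and Step 1, this gives $-s\bar h\le o(\Lambda)$ and $\int dh\wedge d^ch\wedge\omega_0\le C\Lambda/s$. The latter bound also holds with $\omega$ in place of $\omega_0$, as we saw in §5.2. By Cauchy–Schwarz,

$$\Big|\bar h-\int h\,d\mu\Big|=\frac1V\Big|\int dh\wedge d^c\varphi\wedge(\omega_0+\omega)\Big|\le C\sqrt{\Lambda m/s}.$$

Since $F\le-sh$, we conclude that $\mathcal E\le-s\int h\,d\mu\le o(\Lambda)$. This contradicts Proposition 5.2.2. ∎

### 5.4. Proof of Theorem 1(a)

Let $\mathcal B=C^{3,1/2}(M,\mathbb R^2)/\mathbb R^2$. Given $(s,u)\in[0,1]\times\mathcal B$, solve three equations in turn.

1. Find the unique $\omega=\omega_\varphi$ with $\omega^2$ proportional to $e^{-sh+k\varphi}\omega_0^2$, using the theorems of Aubin and Yau.
2. Find $r$ with $4\,dd^cr\wedge\omega=s\gamma_u^2$ and $\int r\,\omega^2=\bar c$.
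3. Find $u'\in\mathcal B$ with $\gamma_{u'}\wedge\omega=(r\omega^2,0)$.

The last two equations are solvable by (1.2). The map $\mathcal T_s:u\mapsto u'$ gains two derivatives, so it is a compact homotopy. Its fixed points with $r>0$ are smooth, and they are exactly the solutions of (5.1).

Consider the open set of pairs $(s,u)$ for which $r>0$. It has no fixed point on its boundary. Indeed, such a point would satisfy $r\ge0$, $\min r=0$ and $\Delta r\le sr^2$. The strong maximum principle would force $r\equiv0$, contradicting $\bar c>0$.

By Propositions 5.2.2 and 5.3.1, the fixed points in this open set form a bounded set. At $s=0$ we have $\omega=\omega_0$ and $r=\bar c/V>0$, so $\mathcal T_0$ is a constant map and the Leray–Schauder degree is one.

Hence $\mathcal T_1$ has a fixed point with $r>0$. For this fixed point, $\eta$ is the Ricci form of $\omega$, the form $\theta$ is harmonic, and $Z(\omega)=0$. ∎
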